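\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\title[Multi-Well Problems at Positive Temperature]{A Structure Result and a First-Order Transition for Discrete Multi-Well Problems with $SO(n)$ Symmetry at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gibbs measures of frame-indifferent, finite range lattice Hamiltonians with finitely many non-degenerate wells in dimension $n\ge3$. At every sufficiently low, fixed temperature there are finitely many renormalized wells with the following property: up to events which are superexponentially rare at surface order, the macroscopic deformation is piecewise rigid, with a $BV$ gradient lying exactly in these wells. The macroscopic free energy is minimal precisely on their quasiconvex hull. If one well has slightly larger energy but more vibrational entropy than the others, the crystal undergoes a first-order transformation with latent heat on cooling. No symmetry or compatibility between the wells is assumed. The proof uses neither reflection positivity nor a cluster expansion.
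\end{abstract}

\maketitle

\section{Introduction}

The continuum theory of martensite \cite{BJ87} rests on two postulates. At a given temperature the stress-free states of a crystal form finitely many wells $SO(n)U_j$, and at a critical temperature this set of wells changes abruptly. In this article we derive both postulates, together with the rigidity of states of finite surface energy, from the statistical mechanics of a general class of lattice Hamiltonians.

Our starting point is the theorem of Kitavtsev, Lauteri, Luckhaus and R\"uland \cite{KLLR}, which followed \cite{KLR15}, \cite{ALP17}. It states that lattice deformations whose multi-well energy is of surface order converge to piecewise rigid maps. This is a zero temperature statement. At positive temperature the energy is of volume order, and one has to allow for droplets of all phases with positive density. Thermal expansion moves the wells, and entropy takes part in deciding which of them are stable. An analogue of \cite{KLLR} therefore requires control of the free energy up to errors of surface order, although its volume term is not explicit.

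We obtain two results. Theorem \ref{thm:main} is the compactness and structure theorem at fixed positive temperature, in the form of a large deviation bound of surface order. It implies that a free crystal acquires a spontaneous strain. Theorem \ref{thm:transition} establishes a thermally driven first-order transition between austenite and martensite.

Let us recall what was known. Koteck\'y and Luckhaus \cite{KL14} proved a large deviation principle of volume order with a quasiconvex free energy, but this does not identify the minimizers of that energy. For \emph{one} well, Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM} obtained local strict convexity at low temperature by the renormalization group. In \cite{HMR14} geometric rigidity gives rotational order in a planar one-well model. Phase coexistence for gradient fields is known for special scalar mixtures of centred Gaussians \cite{BK07}, \cite{B21}; see \cite{BCS26} for recent work on non-convex gradient models. Pirogov--Sinai theory for continuous spins \cite{DZ86} needs massive fluctuations, whereas phonons are massless and couple droplets through a non-summable kernel. To our knowledge, neither spontaneous strain nor a martensitic transition had been proved for anharmonic frame-indifferent multi-well Hamiltonians in three dimensions.

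The proof has three parts. First, we perturb the Gibbs variational principle by a small \emph{reward} for inhomogeneity of the mean strain. A minimizer automatically obeys a Gaussian domination bound, so its defects are sparse. Secondly, we condition two independent copies of this state on the union of their defects. The conditioned measure is symmetric and, after the defects have been integrated out scale by scale, log-concave. This gives a transport inequality without a volume error. Thirdly, we assemble a homogeneous competitor from random translates of the state. The transport inequality turns the comparison with this competitor into a stress--strain law, and the elastic energy so obtained outweighs the reward.

Several tools are borrowed. These are Gaussian domination \cite{FSS76}, the exchange of two replicas (cf. \cite{S05}), multiscale decompositions of sparse sets \cite{FS81}, the Langevin coupling \cite{FS97}, convexification by the determinant \cite{FT02}, \cite{CDKM06}, \cite{ABKM}, and Matheron's dead leaves tessellation.

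\subsection{Outline of the article}
Section \ref{sec:setup} contains the model and Theorem \ref{thm:main}. The extremal state is constructed in Section \ref{sec:extremal}, and the replica argument is given in Section \ref{sec:replica}. Section \ref{sec:rigid} provides a deterministic rigidity estimate. We prove Theorem \ref{thm:main} in Section \ref{sec:proof} and treat the transformation in Section \ref{sec:transition}.

\section{The Set-Up and the Main Result}
\label{sec:setup}

\subsection{Set-up}

\subsubsection{Cells and wells}
Let $n\ge3$, $r\ge2$ and $\Lambda=\{0,\dots,r\}^n$. The strain of a lattice map $u$ in the \emph{cell} $x\in\Z^n$ is
\[
D_xu=(u(x+a)-u(x))_{a\in\Lambda}\in\M:=\{e\in(\R^n)^\Lambda: e_0=0\},\qquad d:=\dim\M .
\]
A matrix $F$ is identified with $(Fa)_{a\in\Lambda}\in\M$. Let $K=\bigcup_{j=1}^kSO(n)U_j\subset\M$ be a union of distinct wells with $\det U_j>0$.

\subsubsection{Hamiltonian}
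The cell energy is $h=h_0+b$, where $h_0,b\in C^3(\M)$ are frame-indifferent, i.e. invariant under $e\mapsto Re$ for $R\in SO(n)$. We assume
\begin{align}\label{eq:h}
h_0=0\text{ on }K,\qquad h_0\ge c\dist^2(\cdot,K),\qquad |D^2h_0|+|D^3h_0|\le C,
\end{align}
and that $\varepsilon:=\|b\|_{C^3(\M)}$ is small. For $\Omega=(0,1)^n$ and large $m$ put
\[
X=\{0,\dots,m-1\}^n,\quad X^+=X+\Lambda,\quad V=\{r,\dots,m-1\}^n,\quad H(u)=\sum_{x\in X}h(D_xu).
\]
Every cell which contains a site of $V$ belongs to $X$.

\subsubsection{Gibbs measure and free energy}
Let $\mu_m=Z_m^{-1}e^{-\beta H(u)}du$ be the Gibbs measure on maps $u:X^+\to\R^n$ with $u(0)=0$. Writing $I$ for multilinear interpolation, we regard $u_m(x)=m^{-1}Iu(mx)$ as an element of $L^2(\Omega,\R^n)$ modulo constants. For boundary values $\xi:X^+\setminus V\to\R^n$ let $Z(\xi)$ be the integral of $e^{-\beta H}$ over $u|_V$, with $u=\xi$ off $V$. Set
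\[
W(F)=\liminf_{m\to\infty}-m^{-n}\log Z(Fx),\qquad f=\liminf_{m\to\infty}-m^{-n}\log\sup_\xi Z(\xi).
\]

\subsubsection{Remarks on the assumptions}
\begin{itemize}
\item The wells are arbitrary. They may or may not be rank-one connected, and their elastic moduli may differ. The term $b$ allows for different depths.
\item Neighbouring cells overlap because $r\ge2$. As in \cite[Section 5]{KLLR}, this is the source of interfacial energy. Constraints such as non-interpenetration are excluded by \eqref{eq:h}.
\item The condition $n\ge3$ is used in an essential way.
\end{itemize}

\subsection{The main result}

\begin{thm}\label{thm:main}
There is $c>0$, depending only on $h_0$, such that the following holds for every $\eta>0$ once $\beta$ is large and $\varepsilon$ is small enough. There are a non-empty set $J\subset\{1,\dots,k\}$ and matrices $U_j(\beta)$ with $|U_j(\beta)-U_j|\le\eta$ such that
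\[
K_\beta=\bigcup_{j\in J}SO(n)U_j(\beta),\qquad \mathcal S=\{v\in W^{1,\infty}(\Omega,\R^n):\nabla v\in BV(\Omega,K_\beta)\}
\]
have these properties.
\begin{itemize}
\item[(i)] For every closed set $\mathcal C\subset L^2(\Omega,\R^n)/\R^n$, with $\inf\emptyset=\infty$,
\[
\limsup_{m\to\infty}m^{1-n}\log\mu_m(u_m\in\mathcal C)\le-\beta\inf_{v\in\mathcal C\cap\mathcal S}\big(c|D\nabla v|(\Omega)-\eta\big).
\]
\item[(ii)] If $v\in\mathcal S$ is affine on the pieces of a finite polyhedral partition, then every neighbourhood $\mathcal U$ of $v$ satisfies $\liminf m^{1-n}\log\mu_m(u_m\in\mathcal U)>-\infty$.
\item[(iii)] We have $\log Z_m=-fm^n+O(m^{n-1})$. Moreover $W\ge f$, with equality exactly on the quasiconvex hull $K_\beta^{qc}$.
\end{itemize}
\end{thm}

By (i) and (ii), $K_\beta$ is determined by the Gibbs measures and does not depend on $\eta$. The maps in $\mathcal S$ have the form found in \cite{DM95}, \cite{KLLR}:
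\[
\nabla v=\sum_{j\in J}\sum_{i=1}^\infty R_{j,i}U_j(\beta)\chi_{j,i},
\]
with rotations $R_{j,i}$ and a Caccioppoli partition $(\chi_{j,i})$.

The sets $\{v\in\mathcal S:|D\nabla v|(\Omega)\le T\}$ are compact. Hence (i) and the entropy inequality give the exact counterpart of \cite[Theorem 1]{KLLR}: under any probability measures with relative entropy $O(m^{n-1})$ with respect to $\mu_m$, the laws of $u_m$ are tight, and all their limits are carried by $\mathcal S$. Under $\mu_m$ itself the limits satisfy $|D\nabla v|(\Omega)\le\eta/c$. By the isoperimetric inequality $\nabla v$ then equals a single matrix of $K_\beta$ outside a set of volume $O(\eta)$. We do not claim that the bounds in (i) and (ii) match.

\subsection{Conventions}
The constants $c,C$ depend only on $n,r,h_0$. We fix $\eta$ small, put
\[
\delta=\eta^2,\qquad M=\delta^{-2},
\]
and then take $\beta$ large and $\varepsilon$ small. The symbols $o(1)$ and $o(\beta)$ refer to $\beta\to\infty$, $\varepsilon\to0$ at fixed $\eta$, uniformly in $m$ and in the boundary data. We write $S$ for differential entropy and $\Ent(\cdot|\cdot)$ for relative entropy. Independent Gaussian trial fields and \eqref{eq:h} give $|f|\le\varepsilon\beta+C\log\beta=o(\beta)$.

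For neighbours $x\sim y$ and matrices $F,F'$ the overlap of cells yields
\begin{align}\label{eq:overlap}
|F-F'|\le C(|D_xu-F|+|D_yu-F'|).
\end{align}
We fix $\delta_0\in(0,1)$ so small that neighbouring cells cannot be within $2\delta_0$ of different wells.

Let $\mathcal J(e)=c_0\int_{[0,1]^n}\det\nabla Ie$. For $F\in K$ the form $D^2h_0(F)$ is non-negative with kernel $\{AF:A^T=-A\}$. On this kernel $D^2\mathcal J(F)[AF,AF]=c_0\det F\operatorname{tr}(A^TA)$ is positive. So for $c_0$ and $\delta_0$ small,
\begin{align}\label{eq:null}
D^2h(e)+D^2\mathcal J(e')\ge c\quad\text{if }|e-F|,|e'-F|\le\delta_0\text{ for some }F\in K.
\end{align}

Finally, let $\zeta,\zeta'$ be centred random vectors with second moments at most $C/\beta$, and let $|D^2g|\le C$. Subtracting the affine part of $g$ at $0$ gives
\begin{align}\label{eq:compare}
|\E g(\zeta)-\E g(\zeta')|\le C\beta^{-1/2}\|\zeta-\zeta'\|_{L^2}\le C/\beta .
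\end{align}

\section{An Extremal State}
\label{sec:extremal}

We work with a slightly more general \emph{Dirichlet problem}. The domain $\Omega$ is the unit cube, or its union with its translate by $3e_1$, and $X,X^+,V$ are defined accordingly. Given $\xi$, an anchor $u^\circ:V\to\R^n$ and $\kappa\in[0,m^{-2}]$, let
\[
Z=\int\exp\Big(-\beta H(u)-\beta\kappa\sum_V|u-u^\circ|^2\Big)\,du|_V,\qquad u=\xi\text{ off }V.
\]
For a law $\nu$ of $u$ write $\bar u=\E u$, $\bar e_x=D_x\bar u$ and $\zeta_x=D_xu-\bar e_x$. We extend $\bar e$ and $\zeta$ by zero off $X$. For a dyadic cube $Q\subset\Z^n$ of side $\ell_Q\ge1$, let $d_Q(e)$ be the mean of a field $e$ over $Q$ minus its mean over the parent of $Q$. If $e$ has finite support, then $e_x=\sum_{Q\ni x}d_Q(e)$. Moreover, Poincar\'e's inequality and $n\ge3$ give
\begin{align}\label{eq:Q}
\mathcal Q(e):=\sum_Q\ell_Q^{1/2}|d_Q(e)|^2\le C\sum_{x\sim y}|e_x-e_y|^2 .
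\end{align}

\begin{prop}\label{prop:extremal}
There are a law $\nu$, a set $\Gamma\subset X$, vectors $p_x\in\M$ and a linear functional $\mathcal L$ with the following properties. Here $E_0$ is the sum of $\dist^2(\bar e_x,K)$ over those $x\in X$ for which $\dist(\bar e_x,K)\ge\delta_0/4$.
\begin{itemize}
\item[(a)] $\nu\propto\exp\big(-\beta H(u)-\beta\kappa\sum_V|u-u^\circ|^2-\beta M\sum_\Gamma|D_xu-p_x|^2+\mathcal L(u)\big)du$.
\item[(b)] $\log\E\exp\sum_Qa_Q\cdot d_Q(\zeta)\le\frac14\beta^{-1/2}\sum_Q\ell_Q^{-1/2}|a_Q|^2$ for all finite families $(a_Q)$.
\item[(c)] $|\Gamma|\le CE_0$. There is a map $\phi$ with $|D_x\phi|\le C$ on $X$ such that $D_x\phi=\bar e_x$ and $\dist(\bar e_x,K)\le\delta_0/2$ on $X\setminus\Gamma$.
\item[(d)] $-\log Z\ge\beta\E H-S(\nu)+\beta\kappa\sum_V|\bar u-u^\circ|^2-C\beta^{3/4}\big(E_0+\sum_{x\sim y}|\bar e_x-\bar e_y|^2\big)$.
\end{itemize}
\end{prop}

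\begin{proof}
Let $\mathcal M_x$ be the centred maximal function of $|\bar e|$ on $\Z^n$. It is a convex function of $\bar u$. With $M_0=4(1+\max_K|\cdot|)$ put
\begin{align*}
\mathcal F&=\E\Big[\beta H+\beta\kappa\sum_V|u-u^\circ|^2+\beta M\sum_{x\in\Gamma}|D_xu-p_x|^2\Big]-S(\nu),\\
\Psi&=\beta^{1/2}\mathcal Q(\bar e)+\beta^{3/4}\sum_{x\in\Gamma}\big(1_{\dist(p_x,K)\ge\delta_0/2}+(\mathcal M_x-M_0)_+\big).
\end{align*}
We minimize $\mathcal F-\Psi$ over $(\nu,\Gamma,p)$. By \eqref{eq:h} and \eqref{eq:Q}, the second moments and the $p_x$ are bounded along a minimizing sequence. The functional is lower semicontinuous, so a minimizer exists.

Fix its $\Gamma$ and $p$, and let $\mathcal L$ be a subgradient of the convex function $\bar u\mapsto\Psi$ at its mean. For any other law $\nu'$, minimality gives
\[
\mathcal F(\nu')-\mathcal L(\bar u')\ge\mathcal F(\nu)-\mathcal L(\bar u)+\beta^{1/2}\mathcal Q(\bar e'-\bar e).
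\]
By the Gibbs variational principle, (a) holds and $\Ent(\nu'|\nu)\ge\beta^{1/2}\mathcal Q(\bar e'-\bar e)$. The dual form of this inequality is (b). Summing over the scales, we obtain
\begin{align}\label{eq:moments}
\|\zeta_x\|_{L^8(\nu)}\le C\beta^{-1/4}.
\end{align}

Adding a cell $x$ to $\Gamma$ with $p_x=\bar e_x$ raises $\mathcal F$ by at most $CM\beta^{1/2}<\beta^{3/4}$. Hence $\dist(\bar e_x,K)<\delta_0/2$ and $\mathcal M_x\le M_0+1$ off $\Gamma$. For $x,y$ in the same cube one has $|\bar u(x)-\bar u(y)|\le C|x-y|(\mathcal M_x+\mathcal M_y)$, as in the usual truncation argument (cf. \cite[Appendix]{FJM02}). In each cube we may therefore take for $\phi$ a Lipschitz extension of $\bar u|_{(X\setminus\Gamma)+\Lambda}$.

Removing a cell $x$ from $\Gamma$ cannot lower the functional either. So either $\mathcal M_x>M_0$, or $\dist(p_x,K)\ge\delta_0/2$ and $|\bar e_x-p_x|\le\beta^{-1/8}$. The maximal theorem, applied to $|\bar e|1_{|\bar e|>M_0/2}$, gives $\sum(\mathcal M_x-M_0/2)_+^2\le CE_0$. Thus $|\Gamma|+\sum(\mathcal M_x-M_0)_+\le CE_0$, which completes (c). The choice $\Gamma=\emptyset$ shows that the minimum is at most $-\log Z$, and (d) follows.
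\end{proof}

From now on $\nu$ denotes this \emph{extremal state}.

\section{The Replica Argument}
\label{sec:replica}

Let $N_x$, $x\in X$, be independent centred Gaussians in $\M$ with covariance $(\beta M)^{-1}\mathrm{Id}$, independent of $u$. Let $\PP$ be the joint law of $u\sim\nu$ and of the \emph{observation} $y=\zeta+N$. To two observations $y^0,y^1$ we attach the \emph{labels}
\[
l_x=\max\{1,\lceil|y^0_x|/\delta\rceil,\lceil|y^1_x|/\delta\rceil\}.
\]
The cell $x$ is \emph{bad} if $l_x\ge2$. The labels are invariant under exchange of the two replicas.

\subsection{Sparsity of the bad cells}
A \emph{marking} is a finitely supported function $\tau:\Z^n\to\{0,1,\dots\}$. It \emph{dominates} $l$ if for each bad $x$ there is $x'$ with $|x-x'|+l_x\le C_0\tau_{x'}^4$. Here $C_0$ is a large constant depending only on $n$. A random marking is \emph{sparse} if
\[
\E\exp\Big(\beta^{1/4}\sum_{x\in A}\tau_x\Big)\le2^{|A|}\qquad\text{for all finite }A\subset\Z^n.
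\]
We call $y=\zeta'+N$ a \emph{patched observation} if $X$ has a deterministic partition into pieces, on each of which $|\zeta'_x|=|\hat\zeta_{x+z}|$. The deterministic shift $z$ and the copy $\hat\zeta$ of $\zeta$ depend on the piece, and the copies and $N$ are independent.

\begin{lem}\label{lem:marking}
The labels of two independent patched observations are dominated by a sparse marking.
\end{lem}

\begin{proof}
For each piece $Y$ and each dyadic cube $Q$ meeting $Y+z$, fix a base point in $Y\cap(Q-z)$ and let $d_Q=d_Q(\hat\zeta)$. We treat each $N_x$ as the coefficient of one more unit cube based at $x$. Integrating Proposition \ref{prop:extremal}(b) against a Gaussian in $(a_Q)$ gives
\[
\E\prod_{Q\in\mathcal A}\exp\big(\tfrac12\beta^{1/2}\ell_Q^{1/2}|d_Q|^2\big)\le2^{d|\mathcal A|/2}
\]
for each finite family $\mathcal A$. Let $\delta'=\delta/20$. If $|d_Q|>\delta'\ell_Q^{-1/8}$, put $\tau_Q=\lfloor\ell_Q^{1/2}|d_Q|^2/\delta'^2\rfloor\ge\frac12\ell_Q^{1/4}$. Otherwise put $\tau_Q=0$. Let $\tau_x$ be the sum of $\tau_Q$ over all cubes based at $x$, for both observations. There are at most four such cubes of each size, and
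\[
e^{\beta^{1/4}\tau_Q}\le1+e^{-\beta^{1/4}\ell_Q^{1/4}}\exp\big(\tfrac12\beta^{1/2}\ell_Q^{1/2}|d_Q|^2\big).
\]
Expanding the product shows that $\tau$ is sparse.

Cubes with $\tau_Q=0$ contribute at most $\delta$ to $|y_x|$. If $x$ is bad, let $t\ge1$ be the largest $\tau_Q$ among the cubes contributing to $y_x^0$ or $y_x^1$. Those of them with $\tau_Q\ne0$ satisfy $\ell_Q\le(2t)^4$ and $|d_Q|\le\delta'\sqrt{2t}$. So $l_x\le Ct$, and the base point of the maximizing cube serves as $x'$.
\end{proof}

Let $L_i=\beta^{q3^i}$, where $q=q(\eta)\ge1$ is fixed in the proof of Lemma \ref{lem:quenched}. The \emph{mass} of a set is the sum of its marks. An \emph{$L$-component} is a connected component for steps of length at most $L$. Put $\Sigma_0=\{\tau\ge1\}$, and let $\Sigma_{i+1}$ be the union of the $L_i$-components of $\Sigma_i$ with mass at least $4^{i+1}$. The other $L_i$-components are the \emph{islands} of level $i$. Such an island consists of at most three $L_{i-1}$-components (three points if $i=0$). Its diameter is thus at most $3L_i$. Define
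\[
\rho_x=\sum_{i\ge0}\beta^{6\cdot3^i}\,1_{\dist(x,\Sigma_i)\le L_i}.
\]

\begin{lem}\label{lem:levels}
For a sparse marking, $\E\rho_x\le1/\beta$.
\end{lem}

\begin{proof}
It suffices to show that $x\in\Sigma_i$ has probability at most $\exp(-\frac12\beta^{1/4}4^i)$. This is clear for $i=0$. For $i\ge1$, the $L_{i-1}$-component $A$ of $x$ in $\Sigma_{i-1}$ has some mass $t\ge4^i$. For each $i'<i$ it has at most $t4^{-i'-1}$ components at scale $L_{i'}$. Joining components scale by scale gives a spanning tree of $A$ whose edge vectors $z_e$ satisfy
\[
\sum_e\log|z_e|\le t\sum_{i'\ge0}4^{-i'}\log L_{i'}=4qt\log\beta .
\]
Since $\sum_{z\ne0}|z|^{-n-1}<\infty$, there are at most $(C\beta^{4q(n+1)})^t$ such marked trees rooted at $x$. Each has probability at most $2^te^{-\beta^{1/4}t}$. It remains to sum over $t$.
\end{proof}

\subsection{Concentration given the labels}
A family $g_x\in C^2(\M)$, $x\in X$, is \emph{admissible with sizes $\alpha_x$} if
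\[
|D^2g_x|\le\beta^{1/2},\qquad|Dg_x|\le\alpha_x/\delta,\qquad|Dg_x(\zeta)|\le\alpha_x\ \text{ for }|\zeta|\le4d\delta .
\]

\begin{lem}\label{lem:quenched}
Let $g_x$ be admissible and $Y=\sum_x(g_x(\zeta^0_x)-g_x(\zeta^1_x))$. If $\tau$ dominates $l$, then under $\PP\otimes\PP$
\[
\frac{d^2}{ds^2}\log\E[e^{sY}|\,l\,]\le\sum_x(C/\beta+\rho_x)\alpha_x^2\qquad\text{for }|s|\le1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: Convex cell potentials.}
Let $e^{-\beta\chi(\zeta)}$ be the probability that $|\zeta+N_x|\le\delta$. By Pr\'ekopa's theorem $\chi$ is convex. Also $D^2\chi=M-\beta M^2\mathrm{Cov}(y)$, where $y$ has density proportional to $e^{-\psi}$ on $\{|y|\le\delta\}$ and $\psi(y)=\frac12\beta M|y-\zeta|^2$. For $|\zeta|\ge\delta$ and $y_*=\delta\zeta/|\zeta|$, on this ball
\[
\frac{\beta M|\zeta|}{2\delta}|y-y_*|^2\le\psi(y)-\psi(y_*)\le\nabla\psi(y)\cdot(y-y_*).
\]
The right-hand side has mean at most $d$ by the divergence theorem. Hence $0\le D^2\chi\le M$, and $D^2\chi\ge M/2$ for $|\zeta|\ge4d\delta$.

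We use the variable $v=(u^0-\bar u,u^1-\bar u)$, which vanishes off $V$, and the parameters $p=(s,(y_x)_{x\text{ bad}})$ with $y_x=(y_x^0,y_x^1)$. For $P\subset X$ put
\[
|v|_P^2=\sum_{x\in P}(|D_xv|^2+\kappa|v(x)|^2),\qquad|p|_P^2=\sum_{x\in P}\alpha_x^2s^2+\sum_{x\in P\text{ bad}}|y_x|^2 .
\]
Let $G_x(v,p)$ be the sum over both replicas of the following terms:
\begin{itemize}
\item the terms of the Hamiltonian in Proposition \ref{prop:extremal}(a) belonging to $x$, with $\mathcal L$ split into single-site terms;
\item $\frac\beta2D^2\mathcal J(D_x\phi)[\zeta_x,\zeta_x]$, whose sum over $X$ vanishes since the determinant is a null Lagrangian;
\item $\beta\chi(\zeta_x)$ if $x$ is not bad, and $\frac12\beta M|\zeta_x-y_x|^2+\beta M|y_x|^2$ if it is;
\item $\mp sg_x(\zeta_x)+C\alpha_x^2s^2/\beta$, with the minus sign for replica $0$.
\end{itemize}
There are measures $\pi_x$ supported in $\{|y_x|\le l_x\}$ such that
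\begin{align}\label{eq:repr}
\E[e^{sY}|\,l\,]=\mathrm{const}\cdot e^{2Cs^2\sum\alpha_x^2/\beta}\iint e^{-\sum_xG_x(v,p)}\,dv\prod_{x\text{ bad}}\pi_x(dy_x).
\end{align}
The first three items have Hessian at least $c\beta M|D_x\dot v|^2$ if $x$ is bad, if $x\in\Gamma$, or, for a given replica, if $|\zeta_x|\ge4d\delta$. In the remaining case \eqref{eq:null} and Proposition \ref{prop:extremal}(c) give $c\beta|D_x\dot v|^2$. Admissibility, $M=\delta^{-2}$ and Young's inequality now yield
\begin{align}\label{eq:hess}
\lambda_i|\dot v|_P^2\le D^2G_P[(\dot v,\dot p),(\dot v,\dot p)]\le\lambda_+|\dot v|_P^2+B_i|\dot p|_P^2
\end{align}
for $i=0$ and $P=\{x\}$. Here $\lambda_0=c\beta$, $\lambda_+=CM\beta$ and $B_i=\beta^{2\cdot3^i}$.

\emph{Step 2: Elimination of the islands.}
Assign each bad cell to one marked point which dominates it. We integrate out the $y_x$ level by level. Before level $i$ is treated, $X$ is partitioned into \emph{blocks} $P$. Each block carries a potential $G_P$ which satisfies \eqref{eq:hess} and depends only on $v|_{P+\Lambda}$, on $s$, and on the remaining $y_x$ with $x\in P$. A block is either a single cell, or it has a level $i'<i$, diameter at most $4L_{i'}$ and distance at least $L_{i'}/2$ from $\Sigma_{i'+1}$.

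Let $\mathcal I$ be an island of level $i$. Merge all blocks within distance $L_i/4$ of $\mathcal I$ into one block $P$. It lies in the $L_i/3$-neighbourhood of $\mathcal I$. So it has the required geometry, and different islands of level $i$ give disjoint blocks. Let $G$ be the sum of the merged potentials, and let $O=\{x\in V:\dist(x,\mathcal I)\le L_i/8\}$. Write $y$ for the variables assigned to $\mathcal I$ and $p$ for the other parameters. The product measure $\pi$ of the $y$-variables has support of diameter $R$, where $R^2\le C4^{C(i+1)}\le\beta^{3^i}$. Put
\[
\Phi=-\log\int e^{-G}\,dv|_O,\qquad\hat\Phi=-\log\int e^{-\Phi}\,\pi(dy).
\]
Let $[v]_P$ be the minimum of $|\cdot|_P$ over all fields which agree with $v$ off $O$. Then $\Phi$ satisfies \eqref{eq:hess} with $[\dot v]_P$ in place of $|\dot v|_P$. The lower bound is Pr\'ekopa's theorem for $G-\frac12\lambda_i[v]_P^2$. The upper bound follows by shifting $v|_O$ by the minimizing extension and differentiating twice. In Step 3 we show that
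\begin{align}\label{eq:decay}
|\partial_v\Phi(v,p,y)\dot v-\partial_v\Phi(v,p,y')\dot v|\le2^{-i}[\dot v]_P\qquad\text{for }y,y'\in\operatorname{supp}\pi .
\end{align}
By the Cauchy--Schwarz inequality for $D^2\Phi$, the oscillation of $\partial_p\Phi\,\dot p$ in $y$ is at most $RB_i|\dot p|_P$. The Hessian of $\hat\Phi$ is the mean of the Hessian of $\Phi$ minus the variance of its first derivative. It is therefore at least
\[
\lambda_{i+1}[\dot v]_P^2-2R^2B_i^2|\dot p|_P^2,\qquad\lambda_{i+1}:=\lambda_i-2\cdot4^{-i}\ge\lambda_0/2 .
\]
Define
\[
G_P=\hat\Phi+R^2B_i^2|p|_P^2+\tfrac12\lambda_{i+1}\big(|v|_P^2-[v]_P^2\big).
\]
Since $B_i+2R^2B_i^2\le B_{i+1}$, this satisfies \eqref{eq:hess} at level $i+1$. The integral over $v|_O$ of the Gaussian given by the last term is a constant. The $y_x$-part of the middle term is compensated by changing the remaining $\pi_x$, which keeps their supports. Its $s$-part is compensated by a factor $\exp(R^2B_i^2s^2\sum_P\alpha_x^2)$ in \eqref{eq:repr}.

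After finitely many levels no $y_x$ is left, and the remaining integral is log-concave in $s$ by Pr\'ekopa's theorem. The extracted factors contribute at most $\sum_x\rho_x\alpha_x^2$ to the second derivative. This gives the claim.

\emph{Step 3: Proof of \eqref{eq:decay}.}
Suppose first that $y$ and $y'$ differ only in the cells assigned to one point $x_0\in\mathcal I$. Run the Langevin dynamics of $G(\cdot,p,y)$ and of $G(\cdot,p,y')$ in the variables $v|_O$ with the same noise. By uniform convexity the pair has a stationary law, and its marginals are the two Gibbs measures. The difference $z$ of the two fields is supported in $O$ and solves an equation without noise.

Let $\omega=\varrho^\theta$ with $\varrho(x)=1+|x-x_0|$ and $\theta\in(0,1)$. Stationarity of $\sum\omega|z|^2$ gives
\begin{align}\label{eq:stat}
\E\sum_{P'}A_{P'}[(z,y-y'),(\omega z,0)]=0 .
\end{align}
Here $P'$ runs over the merged blocks, and $A_{P'}$ is the Hessian of $G_{P'}$ averaged over the segment joining the two states. By the geometry of the blocks, $\varrho$ varies by a bounded factor on each $P'+\Lambda$. So for any value $\omega_{P'}$ of $\omega$ on $P'$,
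\[
|(\omega-\omega_{P'})z|_{P'}\le C\theta\,\omega_{P'}\big(|z|_{P'}+\|z/\varrho\|_{\ell^2(P'+\Lambda)}\big).
\]
Hardy's inequality on $\Z^n$, applied to $\omega^{1/2}z$, gives $\sum\omega\varrho^{-2}|z|^2\le C\sum\omega(x)|D_xz|^2$ for small $\theta$. Choose $\theta=c/M$, so that these errors are absorbed in \eqref{eq:stat}. On the blocks where $y\ne y'$ we have $\omega\le C4^{4(i+1)}$. Hence
\begin{align}\label{eq:weighted}
\E\sum_{P'}\omega_{P'}\big(\lambda_+|z|_{P'}^2+B_i|y-y'|_{P'}^2\big)\le\beta^{C3^i},
\end{align}
with $C$ independent of $q$.

Given $\dot v$, let $\bar v$ be its mean over the ball $B(x_0,L_i/20)$ if this ball lies in $V$. Otherwise let $\bar v=0$; in that case $\dot v$ vanishes on a fixed fraction of $B(x_0,L_i/10)$. A cut-off gives a field $\tilde v$ which equals $\bar v$ on $B(x_0,L_i/40)$ and $\dot v$ outside $B(x_0,L_i/20)\cap V$. By Poincar\'e's inequality,
\[
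\sum_{P'}\omega_{P'}^{-1}|\tilde v|_{P'}^2\le CL_i^{-\theta}|\dot v|_P^2 .
\]
As $\tilde v=\dot v$ off $O$, integration by parts gives $\partial_v\Phi\,\dot v=\E[\partial_vG\,\tilde v]$. The left side of \eqref{eq:decay} thus equals $|\E\sum_{P'}A_{P'}[(z,y-y'),(\tilde v,0)]|$. By \eqref{eq:weighted} it is at most $\beta^{C3^i}L_i^{-\theta/2}|\dot v|_P$. We minimize over $\dot v|_O$, sum over the fewer than $4^{i+1}$ points of $\mathcal I$, and take $q=C/\theta$ with $C$ large.
\end{proof}

\begin{prop}\label{prop:transport}
\begin{itemize}
\item[(a)] $\E|u(x)-\bar u(x)|^2\le C/\beta$ for all $x$.
\item[(b)] Let $\PP'$ be a law of a pair $(u',y')$ in which $y'$ is a mixture of patched observations. Then for every admissible family,
\[
\sum_x\big(\E'g_x(D_xu'-\bar e_x)-\E g_x(\zeta_x)\big)\le\Ent(\PP'|\PP)+\frac C\beta\sum_x\alpha_x^2 .
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $T(l)$ be the supremum over $|s|\le1$ of the second derivative in Lemma \ref{lem:quenched}. By Lemmas \ref{lem:marking}--\ref{lem:quenched}, its mean is at most $C\beta^{-1}\sum\alpha_x^2$ under both $\PP\otimes\PP$ and $\PP'\otimes\PP$. Under $\PP\otimes\PP$ the exchange symmetry gives $\E[Y|\,l\,]=0$. Hence
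\[
\E[Y^2|\,l\,]\le T(l),\qquad\log\E[e^Y|\,l\,]\le T(l).
\]
The first bound yields $\Var(\sum a_x\cdot\zeta_x)\le C\beta^{-1}\sum|a_x|^2$. This implies (a), because the gradient of the Green function of $\Z^n$ is square summable. For (b), apply the entropy inequality to $Y$ and the conditional laws of $\PP'\otimes\PP$ and $\PP\otimes\PP$ given $l$. Then average over $l$ under $\PP'\otimes\PP$ and use the chain rule for relative entropy.
\end{proof}

\section{A Rigidity Estimate}
\label{sec:rigid}

We need a rotation field of bounded variation which approximates the mean strain in $\ell^2$. We use the rigidity estimate of \cite{FJM02}: on a ball, $\min_{F\in SO(n)U}\|\nabla v-F\|_{L^2}\le C\|\dist(\nabla v,SO(n)U)\|_{L^2}$.

\begin{lem}\label{lem:rigid}
Let $K'=\bigcup_jSO(n)U_j'$ with $|U_j'-U_j|\le\delta_0$. For every $u:X^+\to\R^n$ there is $F:X\to K'$ with
\[
\sum_x|D_xu-F_x|^2+\sum_{x\sim y}|F_x-F_y|\le CE',\qquad E':=m^{n-1}+\sum_x\dist^2(D_xu,K').
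\]
\end{lem}

\begin{proof}
It suffices to treat one cube $Q=[0,m]^n$. Let $A=1_Q\nabla Iu$. On $x+[0,1)^n$ let $j$ be the index of the well nearest to $D_xu$, and let $\varrho=\dist^2(D_xu,K')$. Extend $\varrho$ by zero and add the indicator function of the unit neighbourhood of $\partial Q$. Then $\int\varrho\le CE'$. The index $j$ jumps only next to unit cubes on which $\varrho\ge c$. For $1\le t\le m$ put
\[
\varrho_t(x)=t^{1-n}\int(1+|x-y|/t)^{-n-1}\varrho(y)\,dy .
\]
Thus $\int\varrho_t\le CtE'$ and $|\nabla\varrho_t|+|\partial_t\varrho_t|\le C\varrho_t/t$. Let $\varphi_t$ be a standard mollifier of radius $t$ and $w_t=t\nabla\varphi_t*A$. Put $s=(A^TA-U_j'^TU_j')1_{Q\cap\{\varrho\le1\}}$ and $s_t=|t\nabla\varphi_t*s|$. Since $|s|^2\le C\varrho$, Plancherel's theorem gives $\iint s_t^2\,dx\,dt/t\le CE'$.

\emph{Step 1: Balls with little energy.} Let $\gamma=1/(2n-2)$. We claim that
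\begin{align}\label{eq:light}
|w_t|\le C(s_t+t^{-\gamma}\varrho_t)\qquad\text{where }t^{1/2}\varrho_t\le C .
\end{align}
If $B=B(x,t)$ misses $Q$, then $w_t(x)=0$. If $B$ meets $\partial Q$, then $\varrho_t(x)\ge c$, so $t\le C$ and the claim is trivial.

Let $B\subset Q$. By the relative isoperimetric inequality, one index $j$ occupies all of $B$ except for a fraction $C\varrho_t^{n/(n-1)}\le Ct^{-\gamma}\varrho_t$. So there is $F\in SO(n)U_j'$ with $\avg_B|A-F|^2\le Ct^{-\gamma}\varrho_t$. We have
\[
2\operatorname{sym}(F^T(A-F))=A^TA-F^TF-(A-F)^T(A-F),
\]
and this differs from $s$ by at most $Ct^{-\gamma}\varrho_t$ in mean over $B$. Second derivatives of a map are linear combinations of first derivatives of its symmetrized gradient. This proves \eqref{eq:light}.

\emph{Step 2: Splitting $A$.} Call a field \emph{controlled} if it is a sum $A'+A''$ with $\|\nabla A'\|_{L^1}+\|A''\|_{L^2}^2\le CE'$. Let $A_t=\varphi_t*\varphi_t*A$ and $\psi_t(x)=2t^{-1}x\varphi_t(x)$. Then $\int\psi_t=0$ and $-t\partial_tA_t=\psi_t*w_t$, with one index contracted. Let $\vartheta_t=\vartheta(t^{1/2}\varrho_t)$, where $\vartheta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then
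\begin{align*}
A={}&(A-A_1)+A_m-\int_1^m\vartheta_t\partial_tA_t\,dt\\
&+\int_1^m\big(\psi_t*(\vartheta_tw_t)-\vartheta_t(\psi_t*w_t)\big)\frac{dt}t+\int_1^m\psi_t*((1-\vartheta_t)w_t)\frac{dt}t .
\end{align*}
By \eqref{eq:overlap}, $\|A-A_1\|_{L^2}^2+\|\nabla A_1\|_{L^2}^2\le CE'$. Also $\|\nabla A_m\|_{L^1}\le CE'$.

In the gradient of the first integral we integrate by parts in $t$. The boundary terms are at most $|\nabla A_m|+|\nabla A_1|^2+\varrho_1$. The other terms contain a derivative of $\vartheta_t$. Like the second integral, they involve $w_t$ only on $T_t=\{c\le t^{1/2}\varrho_t\le C\}$, and $|T_t|\le Ct^{3/2}E'$. By \eqref{eq:light}, these terms and the gradient of the second integral have $L^1$ norm at most
\[
C\int_1^m\int_{T_t}\frac{|w_t|}{t}\,dx\frac{dt}t\le C\int_1^m\int\big(s_t^2+t^{-2}1_{T_t}+t^{-1-\gamma}\varrho_t\big)dx\frac{dt}t\le CE'.
\]
In the last integral, split $(1-\vartheta_t)w_t$ into parts bounded by $Cs_t$ and by $Ct^{-\gamma}\varrho_t$. The first part gives a field with squared $L^2$ norm at most $CE'$, by Plancherel's theorem. The second gives a field whose gradient has $L^1$ norm at most $CE'$. So $A$ is controlled.

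\emph{Step 3: Projection.} Averaging $A'$ over unit cubes gives matrices $F'_x$ which satisfy the asserted estimate. Let $F_x\in K'$ be nearest to $F'_x$. This projection is Lipschitz near $K'$. Only $CE'$ cells have $\dist(F_x',K')\ge c$, so $F$ satisfies the estimate too.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

\subsection{A lower bound for the free energy}
We return to the extremal state of a Dirichlet problem. Put
\[
G_j=\{x:x+\Lambda\subset V,\ \dist(\bar e_x,SO(n)U_j)\le\eta\},\qquad e_j(U)=\sum_{x\in G_j}\dist^2(\bar e_x,SO(n)U).
\]
Let the matrix $U_j^*$ be a minimizer of $e_j$ nearest to $U_j$. Then $|U_j^*-U_j|\le2\eta$. Define
\[
E_1=\sum_je_j(U_j^*)+\sum_{x\in X\setminus\bigcup G_j}\dist^2(\bar e_x,K),\qquad E=E_1+m^{n-1}.
\]
With $K^*=\bigcup_jSO(n)U_j^*$ we have $\sum_X\dist^2(\bar e_x,K^*)\le CE$. Moreover $E_0\le E_1$, and $\sum_{x\sim y}|\bar e_x-\bar e_y|^2\le CE$ by \eqref{eq:overlap}.

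Apply Lemma \ref{lem:rigid} to $\bar u$ and $K^*$. For $x\in G_j$ define $R_x\in SO(n)$ by $R_xU_j^*=F_x$ if $|\bar e_x-F_x|\le4\eta$. Otherwise let $R_xU_j^*$ be the point of that well nearest to $\bar e_x$. Let $\gamma_x=\max_{a\in\Lambda}|R_{x+a}-R_x|$ if $x\pm\Lambda\subset G_j$, and $\gamma_x=1$ otherwise. Different sets $G_j$ are not adjacent, so
\[
\Pi_j:=\sum_{x\in G_j}\gamma_x\le C\eta^{-2}E .
\]
Call $j$ \emph{relaxed} if $E+e_j(U_j)\le\eta^8|G_j|$. For such $j$ and $x\in G_j$ put
\[
U_j'=\avg_{y\in G_j}R_y^T\nabla\bar u(y),\qquad\Delta_x=R_x^T\bar e_x-U_j',\qquad\tilde\zeta_x=R_x^T\zeta_x,
\]
where $\nabla\bar u$ is the matrix of forward differences. Then
\begin{align}\label{eq:delta}
|U_j'-U_j^*|^2\le\frac{CE}{|G_j|},\quad|U_j'-U_j|\le C\eta^4,\quad|\Delta_x|\le5\eta,\quad\sum_{G_j}|\Delta_x|^2\le CE .
\end{align}

Let $S_x$ be the conditional entropy of $u(x)$ given the lexicographically earlier sites of $V$. Then $S(\nu)=\sum_VS_x$, and $S_x\le C$ by Proposition \ref{prop:transport}(a). Conditioning reduces entropy, so
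\begin{align}\label{eq:chain}
S(u|_A)\ge\sum_{x\in A}S_x\qquad\text{for }A\subset V .
\end{align}
For a finite set $A\subset\Z^n$ let $\partial A=\{x\in A:x+\Lambda\not\subset A\}$.

\begin{lem}\label{lem:patch}
Let $j$ be relaxed. For every finite $A\subset\Z^n$ there is a centred random field $w_A$, supported in $A$, with $\E|w_A(x)|^2\le C/\beta$, such that for all $g$ with $|D^2g|\le C$
\[
\beta\sum_{x\in A}\E g(D_xw_A)-S(w_A)\le|A|\Big(\avg_{y\in G_j}\big(\beta\E g(\tilde\zeta_y)-S_y\big)+\frac{C\Pi_j}{|G_j|}\Big)+C|\partial A| .
\]
\end{lem}

\begin{proof}
Write $G=G_j$. For $z\in\Z^n$ take uniform variables $\upsilon_z\in[0,1]$ and copies $v^z$ of the field $R^T(u-\bar u)$ on $G$, all independent. Let $z(x)$ minimize $\upsilon_z$ over $z\in G-x$, and put
\[
w(x)=v^{z(x)}(x+z(x)),\qquad w_A=1_Aw .
\]
The point $x^*=x+z(x)$ is uniform in $G$. The probability that $z(\cdot)$ is not constant on $x+\Lambda$ is at most $\sum_{a\in\Lambda}|G\triangle(G-a)|/|G|\le C\Pi_j/|G|$.

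Condition on $\upsilon$. By Proposition \ref{prop:transport}(a), the $L^2$ distance of $D_xw$ from $\tilde\zeta_{x^*}^{z(x)}$ is at most $C\beta^{-1/2}\gamma_{x^*}$ if $z(\cdot)$ is constant on $x+\Lambda$. It is at most $C\beta^{-1/2}$ in any case. So \eqref{eq:compare} gives the bound for the energy. Given $\upsilon$, the patches are independent, and \eqref{eq:chain} shows that the entropy of $w|_A$ is at least $\sum_AS_{x^*}$. Averaging over $\upsilon$ and using the concavity of $S$ concludes the proof.
\end{proof}

For relaxed $j$ let $f_j=\avg_{y\in G_j}(\beta\E h(U_j'+\tilde\zeta_y)-S_y)$. Using $U_j'x+w_A$ as a trial state in arbitrarily large cubes gives
\begin{align}\label{eq:fj}
f\le f_j+C\Pi_j/|G_j| .
\end{align}
The next estimate for the \emph{excess} $\mathcal E=-\log Z-f|V|$ is the core of the proof.

\begin{prop}\label{prop:main}
For every Dirichlet problem,
\begin{align*}
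\mathcal E+C\eta\beta m^{n-1}\ge{}&c\beta\Big(E_1+\sum_{j\text{ not relaxed}}e_j(U_j)\Big)\\
&+\sum_{j\text{ relaxed}}|G_j|\,|f_j-f|+\beta\kappa\sum_V|\bar u-u^\circ|^2 .
\end{align*}
\end{prop}

\begin{proof}
\emph{Step 1: The thermal stress is almost constant.}
Let $j$ be relaxed and drop the index. For $x\in G$ put $W_x(\Delta)=\E h(U'+\Delta+\tilde\zeta_x)$ and $\sigma_x=DW_x(0)$. Let $\bar W,\bar\sigma$ be their averages over $G$. By frame indifference, $\E h(D_xu)=W_x(\Delta_x)$. With
\[
\mathfrak n(\zeta)=Dh(U'+\zeta)-Dh(U')-D^2h(U')\zeta
\]
we have $\sigma_x=Dh(U')+\E\mathfrak n(\tilde\zeta_x)$, and so $|\sigma_x-\bar\sigma|\le C/\beta$. We claim that
\begin{align}\label{eq:stress}
\Theta:=\sum_{x\in G}|\sigma_x-\bar\sigma|^2\le C\eta^2E .
\end{align}

Take $w$ from the proof of Lemma \ref{lem:patch}, independent of $u\sim\nu$. Define
\[
u'(x)=\bar u(x)+R_xw(x),\qquad\zeta'_x=R_x\tilde\zeta^{z(x)}_{x^*}\qquad\text{for }x\in G,
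\]
and $u'=u$, $\zeta'=\zeta$ off $G$. Let $\PP'$ be the law of $(u',\zeta'+N)$, and let $\nu'$ be the law of $u'$. Given $\upsilon$, the field $\zeta'+N$ is a patched observation. As in Lemma \ref{lem:patch}, conditionally on $\upsilon$,
\begin{align}\label{eq:err}
\|D_xu'-\bar e_x-\zeta'_x\|_{L^2}\le\beta^{-1/2}\gamma'_x,\qquad\text{where }\gamma_x'\le C\text{ and }\E\sum_x\gamma'_x\le C\Pi .
\end{align}
By convexity of relative entropy and the formula for Gaussian shifts, $\Ent(\PP'|\PP)\le\Ent(\nu'|\nu)+CM\Pi$.

By Proposition \ref{prop:extremal}(a), $\Ent(\nu'|\nu)$ is a difference of free energies. Both laws have mean $\bar u$, so $\mathcal L$ cancels. For the same reason the two quadratic terms contribute at most $Cm^{n-2}+CM|\Gamma|$. By \eqref{eq:chain} and the uniformity of $x^*$, we have $S(\nu')\ge S(\nu)$. By \eqref{eq:compare} and \eqref{eq:err}, the term $\beta H$ contributes at most
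\[
\beta\sum_G\big(\bar W(\Delta_x)-W_x(\Delta_x)\big)+C\Pi\le\beta\sum_G\big((\bar\sigma-\sigma_x)\cdot\Delta_x+C|\Delta_x|^2\big)+C\Pi .
\]
Here the terms of volume order, $\sum_G(\bar W(0)-W_x(0))$, cancel exactly. Thus $\Ent(\PP'|\PP)\le\beta\Theta+C\beta E$.

Now let $g_x(\zeta)=\beta\eta^{-2}(\bar\sigma-\sigma_x)\cdot\mathfrak n(R_x^T\zeta)$ on $G$, and $g_x=0$ elsewhere. Since $|D\mathfrak n(\zeta)|\le C\min\{|\zeta|,1\}$ and $\delta=\eta^2$, this family is admissible with $\alpha_x=C\beta|\bar\sigma-\sigma_x|$. By \eqref{eq:compare} and \eqref{eq:err}, the left side of Proposition \ref{prop:transport}(b) is at least $\beta\eta^{-2}\Theta-E$. Hence $\eta^{-2}\Theta\le C\Theta+CE$, which gives \eqref{eq:stress}.

\emph{Step 2: Relaxed phases.}
For $|\Delta|\le5\eta$ we have $D^2W_x(\Delta)=D^2h_0(U_j)+O(\eta)$. Therefore
\[
W_x(\Delta_x)\ge W_x(0)+\sigma_x\cdot\Delta_x+c\dist^2(\bar e_x,SO(n)U')-C\eta|\Delta_x|^2 .
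\]
By \eqref{eq:stress} and \eqref{eq:delta}, $|\sum_G(\sigma_x-\bar\sigma)\cdot\Delta_x|\le C\eta E$. By the choice of $U'$,
\[
\sum_G\Delta_x=\sum_GR_x^T(D_x\bar u-\nabla\bar u(x)).
\]
Each component of the bracket is a sum of differences $\nabla_i\bar u(x+a)-\nabla_i\bar u(x)$ of bounded terms, with $a\in\Lambda$. Summation by parts gives $|\sum_G\Delta_x|\le C\Pi$. Since $|\bar\sigma|\le C\eta^4+o(1)$ and $e_j(U_j')\ge e_j(U_j^*)$, we arrive at
\[
\sum_{x\in G_j}\big(\beta\E h(D_xu)-S_x\big)\ge|G_j|f_j+c\beta e_j(U_j^*)-C\eta\beta E .
\]

\emph{Step 3: Conclusion.}
For every other cell, \eqref{eq:h} and \eqref{eq:compare} give
\[
\beta\E h(D_xu)-(S_x+f)1_V(x)\ge c\beta\dist^2(\bar e_x,K)-o(\beta).
\]
There are at most $C\eta^{-8}(E+\sum_{j\text{ not relaxed}}e_j(U_j))$ such cells. We add up and use Proposition \ref{prop:extremal}(d), whose error term is $o(\beta)E$. By \eqref{eq:fj} we may replace $f_j-f$ by its modulus at the price $C\Pi_j=o(\beta)E$. Finally, $C\eta\beta E=C\eta\beta E_1+C\eta\beta m^{n-1}$, and the first part is absorbed for small $\eta$.
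\end{proof}

\subsection{The renormalized wells}
Let $C_*$ exceed the constants of Lemma \ref{lem:patch} by one. We define $K_\beta$ as the set of matrices $U$ with the following property. For every finite $A\subset\Z^n$ there is a centred field $w$, supported in $A$, with $\E|w(x)|^2\le C_*/\beta$ and
\begin{align}\label{eq:Kbeta}
\beta\sum_{x\in A}\E h(U+D_xw)-S(w)\le f|A|+C_*|\partial A| .
\end{align}
This set is invariant under $SO(n)$. From now on $\beta$ and $b$ are fixed and $m\to\infty$.

\begin{lem}\label{lem:limit}
Consider Dirichlet problems with $m\to\infty$ and $\limsup m^{-n}\mathcal E\le0$. Pass to a subsequence with $U_j^*\to U_j^\infty$ and $m^{-n}|G_j|\to\theta_j$.
\begin{itemize}
\item[(a)] We have $m^{-n}E\to0$ and $\sum\theta_j=|\Omega|$. If $\theta_j>0$, then $j$ is eventually relaxed, $f_j\to f$, and $U_j^\infty\in K_\beta$.
\item[(b)] Suppose $\mathcal E\le O(m^{n-1})$. Then along a subsequence $\nabla\bar u_m\to\nabla v$ in $L^2$, where $\nabla v\in BV(\Omega,\bigcup_{\theta_j>0}SO(n)U_j^\infty)$, and
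\[
\liminf m^{1-n}\Big(\mathcal E-\beta\kappa\sum_V|\bar u-u^\circ|^2\Big)\ge\beta\big(c|D\nabla v|(\Omega)-C\eta\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
By Proposition \ref{prop:main}, $m^{-n}E\to0$, and the cells outside the relaxed $G_j$ have vanishing volume fraction. If $\theta_j>0$, it also gives $f_j\to f$, $\Pi_j/|G_j|\to0$ and, by \eqref{eq:delta}, $U_j'\to U_j^\infty$. For fixed $A$ and large $m$, Lemma \ref{lem:patch} then yields \eqref{eq:Kbeta} for $U_j^\infty$. This proves (a).

In (b) we have $E=O(m^{n-1})$. The rescaled fields $F$ of Lemma \ref{lem:rigid} are bounded in $BV$, and their $L^2$ distance from $\nabla\bar u_m$ tends to zero. This gives the limit $v$. At most $CE_0\le CE_1$ pairs of neighbouring cells have different nearest wells. So the phases of $v$ have total perimeter at most $C\liminf m^{1-n}E_1$ in $\Omega$.

This perimeter controls $|D\nabla v|(\Omega)$, as in \cite{DM95}, \cite{KLLR}. Indeed, the density of the diffuse part of $D\nabla v$ is tangent to a well and symmetric in the two derivative indices, and hence vanishes. Jumps are of rank one, so they connect different wells. Proposition \ref{prop:main} now gives the inequality.
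\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
It suffices to prove the theorem for small $\eta$, with $C\eta$ in place of $\eta$.

\emph{Step 1: The form of $K_\beta$.}
Lemma \ref{lem:limit}(a), applied to boundary values which asymptotically realize $f$, shows that $K_\beta\ne\emptyset$. Let $F,F'\in K_\beta$. On the two-cube domain take $\kappa=m^{-2}$, with boundary values and anchor $Fx$ on one cube and $F'x$ on the other. By \eqref{eq:Kbeta}, $\mathcal E\le O(m^{n-1})$. The anchor term in Proposition \ref{prop:main} forces the limit in Lemma \ref{lem:limit}(b) to have the gradients $F$ and $F'$. So both lie in $\bigcup_jSO(n)U_j^\infty$. Hence $K_\beta$ lies within $2\eta$ of $K$ and contains at most one orbit near each well.

\emph{Step 2: Trial states.}
Let $v$ be as in (ii), extended to a Lipschitz map on $\R^n$. Partition $X^+$ according to the pieces of $v$. On each part add to $mv(x/m)$ an independent field from \eqref{eq:Kbeta}. Normalizing to $u(0)=0$ lowers the entropy by at most $C$. The resulting law $\lambda_m$ concentrates at $v$ and satisfies
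\begin{align}\label{eq:trial}
-\log Z_m\le\beta\E_{\lambda_m}H-S(\lambda_m)\le fm^n+C_{v,\beta}m^{n-1}.
\end{align}
If $v$ is affine there is only one part, and we may take $C_{v,\beta}=\eta\beta$.

\emph{Step 3: The upper bound.}
Fix a smooth map $v_0$ and $\lambda\ge0$. Put $u^\circ(x)=mv_0(x/m)$, $\kappa=\lambda m^{-3}$ and
\[
I_\lambda=\inf_{v\in\mathcal S}\big(c|D\nabla v|(\Omega)+\lambda\|v-v_0\|^2\big),
\]
where $\|\cdot\|$ is the $L^2$ norm modulo constants. By Lemma \ref{lem:limit}, applied to nearly optimal boundary values, for large $m$ and all $\xi$ we have
\[
\mathcal E\ge\beta m^{n-1}(I_\lambda-C\eta).
\]
Proposition \ref{prop:main} also gives $\mathcal E\ge c\beta\sum|\nabla\xi|^2-C\beta m^{n-1}$, where the sum runs over the bonds of the connected shell $X^+\setminus V$. Combine these bounds with weights $1-1/\beta$ and $1/\beta$, and integrate along a spanning tree of the shell. For each value of $\xi(0)$,
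\begin{align}\label{eq:int}
\int Z\,d\xi\le\exp\big(-fm^n-m^{n-1}((\beta-1)I_\lambda-C\eta\beta)\big).
\end{align}
For $\lambda=0$ this bounds $Z_m$. With \eqref{eq:trial} it yields $\log Z_m=-fm^n+O(m^{n-1})$.

In $\mu_m$ we may replace the normalization $u(0)=0$ by the condition that the mean of $u-u^\circ$ over $V$ lies in $[0,1)^n$. If then $\|u_m-v_0\|\le\rho$, we have $\kappa\sum_V|u-u^\circ|^2\le C\lambda\rho^2m^{n-1}$ and $|u(0)|\le m^n$ for large $m$. So \eqref{eq:trial} and \eqref{eq:int} give
\[
\limsup m^{1-n}\log\mu_m(\|u_m-v_0\|\le\rho)\le-(\beta-1)I_\lambda+C\eta\beta+C\beta\lambda\rho^2 .
\]
Given $v_1\in L^2$, choose $v_0$ within $\rho/2$ of $v_1$, take $\lambda=1/\rho$, and let $\rho\to0$. By compactness in $BV$, $\liminf I_\lambda$ is at least $c|D\nabla v_1|(\Omega)$ if $v_1\in\mathcal S$, and is infinite otherwise. This proves (i) for compact sets.

For $T$ large, \eqref{eq:h} and \eqref{eq:trial} give $\mu_m(H>Tm^n)\le e^{-m^n}$. On the complement of this event $u_m$ is bounded in $H^1(\Omega)/\R^n$. So (i) holds for closed sets.

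\emph{Step 4: Proof of (ii) and (iii).}
By Steps 2 and 3, $\Ent(\lambda_m|\mu_m)=O(m^{n-1})$, while $\lambda_m(u_m\in\mathcal U)\to1$. The entropy inequality gives (ii).

Recall that $F\in K_\beta^{qc}$ if and only if $\int_\Omega\dist^2(\nabla v,K_\beta)$ has infimum zero over the $H^1$ maps with boundary values $Fx$ (see \cite{M99}). If $W(F)=f$, then Lemma \ref{lem:limit}(a) shows that $\bar u_m$ is such a minimizing sequence. Conversely, let $v$ be piecewise affine with boundary values $Fx$. On each piece use the field from \eqref{eq:Kbeta} for the matrix of $K_\beta$ nearest to $\nabla v$. This trial state gives
\[
W(F)\le f+C\beta\int_\Omega\big(\dist(\nabla v,K_\beta)+\dist^2(\nabla v,K_\beta)\big)dx .
\]
Since $W\ge f$ by definition, (iii) follows.
\end{proof}

\section{Thermally Driven Transformations}
\label{sec:transition}

\subsection{Setting}
Let $k\ge2$. We call the first well \emph{austenite} and the others \emph{martensite}. Let $h=h_0+th_1$ with $t>0$, where $h_1$ is frame-indifferent and bounded in $C^3$, with $h_1(U_1)=1$ and $h_1(U_j)=0$ for $j\ge2$. This Hamiltonian does not depend on the temperature. Put $q_j(e)=\frac12D^2h_0(U_j)[e,e]$, and let
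\[
g_j=\lim_{m\to\infty}-m^{-n}\log\int\exp\Big(-\sum_Xq_j(D_xv)\Big)dv|_V,\qquad v=0\text{ off }V,
\]
be the usual harmonic free energy of the well $j$. We assume that the austenite has the largest vibrational entropy, that is,
\[
s_0:=\min_{j\ge2}g_j-g_1>0 .
\]
This holds whenever the austenite is sufficiently soft. We now write $f=f(\beta)$. This function is concave, and its derivative is the energy per site. Constants may also depend on $h_1$.

\subsection{The main result}

\begin{thm}\label{thm:transition}
For every $\theta\in(0,s_0/2)$ the following holds for all sufficiently small $t>0$.
\begin{itemize}
\item[(i)] If $s_0/2\le\beta t\le s_0-\theta$, then $K_\beta=SO(n)U_1(\beta)$.
\item[(ii)] If $s_0+\theta\le\beta t\le2s_0$, then $K_\beta$ consists of martensitic wells only.
\item[(iii)] There is $\beta_c$ with $|\beta_ct-s_0|\le\theta$ at which the energy per site jumps:
\[
f'(\beta_c-)-f'(\beta_c+)\ge(1-\theta)t .
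\]
\end{itemize}
\end{thm}

By Step 1 of the previous proof, $U\in K_\beta$ exactly when the Dirichlet problem with boundary values and anchor $Ux$ and $\kappa=m^{-2}$ has excess at most $O(m^{n-1})$. So $K_\beta$ inherits the lattice symmetries of $h$. For a cubic-to-tetragonal Hamiltonian, for instance, $K_\beta$ in (ii) consists of all three variants.

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
Fix $\eta$ small in terms of $\theta$. For small $t$ and $\beta t\in[s_0/2,2s_0]$ all previous results apply. Put
\[
F_j=\beta th_1(U_j)+g_j+\tfrac n2\log\beta .
\]
By \eqref{eq:null}, the Gaussian field with energy $\beta\sum q_j$ has strains of variance at most $C/\beta$. Using it as a trial state gives $f(\beta)\le F_j+\eta$ for every $j$.

Now let $U=U_j(\beta)\in K_\beta$. Apply Lemma \ref{lem:limit} with boundary values and anchor $Ux$ and $\kappa=m^{-2}$. Then $\theta_j>0$, $f_j\to f$ and $\Pi_j/|G_j|\to0$. Along a subsequence, let $\mathsf e$, $\mathsf q$, $\mathsf s$ be the limits of the averages over $G_j$ of $\E h(U_j'+\tilde\zeta_y)$, $\beta\E q_j(\tilde\zeta_y)$ and $S_y$. Thus $f(\beta)=\beta\mathsf e-\mathsf s$.

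Interpolating between \eqref{eq:moments} and Proposition \ref{prop:transport}(a) gives $\E|\zeta_y|^3\le C\beta^{-7/6}$. So Taylor expansion yields
\begin{align}\label{eq:energy}
\beta\mathsf e=\beta h_0(U_j^\infty)+\beta th_1(U_j)+\mathsf q+O(\eta).
\end{align}
Lemma \ref{lem:patch} with $g=aq_j$, applied in large cubes, gives
\begin{align}\label{eq:harm}
a\mathsf q-\mathsf s\ge g_j+\tfrac n2\log(a\beta)\qquad\text{for }\tfrac12\le a\le2 .
\end{align}
Taking $a=1$ shows that $f(\beta)\ge F_j+\beta h_0(U_j^\infty)-C\eta$. So every well of $K_\beta$ minimizes $F_j$ up to $C\eta$. This proves (i) and (ii).

The same comparison gives $\beta h_0(U_j^\infty)\le C\eta$, and shows that \eqref{eq:harm} is an equality up to $C\eta$ at $a=1$. The choices $a=1\pm\sqrt\eta$ then give $\mathsf q=n/2+O(\sqrt\eta)$. By \eqref{eq:energy},
\begin{align}\label{eq:two}
|\beta\mathsf e-\beta th_1(U_j)-n/2|\le C\sqrt\eta .
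\end{align}
Lemma \ref{lem:patch} with $g=(\beta'/\beta)h(U_j'+\cdot)$ gives $f(\beta')\le\beta'\mathsf e-\mathsf s$ for $\beta'$ near $\beta$. So $\mathsf e$ belongs to the superdifferential $\partial f(\beta)$.

Consider the interval $|\beta t-s_0|\le\theta$. Let $I_A$ be the set of its points at which $\beta\,\partial f(\beta)$ contains a number at least $\beta t+n/2-C\sqrt\eta$. Let $I_M$ be the set of those at which it contains a number at most $n/2+C\sqrt\eta$. Both sets are closed. They cover the interval by \eqref{eq:two}, and they are non-empty by (i) and (ii). So they have a common point $\beta_c$. There $\partial f(\beta_c)$ has length at least $t-C\sqrt\eta/\beta_c\ge(1-\theta)t$, which proves (iii).
\end{proof}

\end{document}
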